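\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\numberwithin{equation}{section}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Cone}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\mathsf g}
\newcommand{\sk}{\mathsf k}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Allen--Cahn solutions asymptotic to the Simons cone]
{Foliation and classification of Allen--Cahn solutions asymptotic to the Simons cone}
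\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m\ge4$. We prove that, for every value of the asymptotic coefficient, the Allen--Cahn equation in $\R^{2m}$ has exactly one global minimizer asymptotic to the oriented Simons cone, and that the graphs of these minimizers foliate $\R^{2m}\times(-1,1)$. Uniqueness was known for the coefficient zero, by a theorem of Lee and Sarnataro. We also prove that every bounded entire solution having the Simons cone as a multiplicity one blow-down is one of these minimizers, up to sign and translation. No symmetry, stability, or rate of convergence is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent This paper classifies the bounded entire solutions of
\begin{equation}\label{eq:AC}
-\Delta u=u-u^3\qquad\text{in }\R^n
\end{equation}
that look, at large scales, like a single transition layer along the Simons cone
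\[
\Cone=\{(x',x'')\in\R^m\times\R^m:|x'|=|x''|\},\qquad n=2m\ge8.
\]
The energy associated with \eqref{eq:AC} is
\[
\E(u;D)=\int_D\Bigl(\frac12|\nabla u|^2+W(u)\Bigr)dx,\qquad W(u)=\frac14(1-u^2)^2,
\]
and a \emph{global minimizer} is a function whose energy cannot be lowered by a compactly supported perturbation. Savin \cite{Savin} showed that bounded global minimizers are one-dimensional when $n\le7$.

For minimal hypersurfaces, the picture near $\Cone$ is complete. The cone is area-minimizing, and its complement is foliated by smooth area-minimizing hypersurfaces \cite{BDG,HS}. Simon and Solomon \cite{SS} proved that the cone and these leaves are, up to translation, the only minimal hypersurfaces asymptotic to $\Cone$ with multiplicity one. The leaves on each side are dilations of one another. Equation \eqref{eq:AC} has no such invariance, and only parts of the corresponding picture have been available.

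Cabr\'e and Terra \cite{CT09,CT10} constructed the \emph{saddle-shaped} solution, which depends only on $|x'|$ and $|x''|$, is odd under their exchange, and is positive for $|x'|>|x''|$. Cabr\'e \cite{Cabre} proved that it is unique, and that it is stable for $n\ge14$. Stability for $n=8,10,12$ is due to Liu, Wang, and Wei \cite{LWWst}. Pacard and Wei \cite{PW} found stable solutions near large leaves of the minimal foliation. Using them as barriers, Liu, Wang, and Wei \cite{LWW} obtained for each $a\in\R$ a global minimizer whose nodal set is asymptotically $|x''|=|x'|+a|x'|^{-\alpha}$, with $\alpha$ as in \eqref{eq:exponents}. Lee and Lee \cite{LL} proved a comparison principle for nodal sets. They asked whether the nodal sets of these minimizers foliate $\R^n$, and whether there are other solutions asymptotic to $\Cone$.

The work closest to ours is that of Lee and Sarnataro \cite{LS}. They proved that global minimizers with these asymptotics are $O(m)\times O(m)$-invariant and are ordered by $a$, and that the minimizer with $a=0$ is unique and saddle-shaped. Their uniqueness argument uses a reflection that exchanges the largest and smallest minimizers with $a=0$. It leaves open whether the family can jump at another value of $a$.

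We show that there are no jumps, and that there are no other solutions of multiplicity one, minimizing or not.

\subsection*{Setup and main results}
Fix $m\ge4$ and $n=2m$. As in \cite{LS}, put
\[
r=|x'|,\qquad s=|x''|,\qquad \rho=\frac{r+s}{\sqrt2},\qquad t=\frac{r-s}{\sqrt2},
\]
and write $x=(r\theta_1,s\theta_2)$ with $\theta_1,\theta_2\in\Sph^{m-1}$. Then $t$ is the signed distance to $\Cone$, and $|x|^2=\rho^2+t^2$. Let $\alpha<\beta$ be the roots of
\begin{equation}\label{eq:exponents}
\gamma^2-(n-3)\gamma+n-2=0,
\end{equation}
so that $1<\alpha\le2$ and $\alpha+\beta=n-3$. Set $c_m=2^{(\alpha-1)/2}$, $H(t)=\tanh(t/\sqrt2)$, $h=H'$, $\sigma=\int_\R h^2$, and $u^*(x',x'')=u(x'',x')$.

\begin{definition}[{\cite[Definition 1.1]{LS}}]
A global minimizer $u:\R^n\to(-1,1)$ belongs to $\M_a$ if, for large $\rho$, one has $\sgn u=\sgn(t-f(\rho,\theta_1,\theta_2))$, where $f$ is continuous and $f=-c_ma\rho^{-\alpha}+o(\rho^{-\alpha})$ uniformly in $\theta_1,\theta_2$.
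\end{definition}

\begin{theorem}\label{thm:foliation}
For every $a\in\R$, the set $\M_a$ has exactly one element $U_a$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $U_a$ is $O(m)\times O(m)$-invariant, $U_{-a}=-U_a^*$, and $U_0$ is saddle-shaped.
\item The map $a\mapsto U_a$ is continuous into $C^\infty_{\mathrm{loc}}(\R^n)$. For every $x$, the map $a\mapsto U_a(x)$ is an increasing homeomorphism of $\R$ onto $(-1,1)$.
\item For all $a\in\R$ and $\psi\in C_c^\infty(\R^n)$, the solution $u=U_a$ satisfies
\begin{equation}\label{eq:hardy}
\int\bigl(|\nabla\psi|^2+(3u^2-1)\psi^2\bigr)\,dx\ge\frac14\int\frac{\psi^2}{\rho^2}\,dx.
\end{equation}
\end{enumerate}
\end{theorem}

Thus the graphs of the $U_a$ foliate $\R^n\times(-1,1)$, and every point of $\R^n$ lies on exactly one of their nodal sets. When $n=8$, the constant in \eqref{eq:hardy} equals the optimal Hardy constant $(n-3)^2/4-(n-2)$ of the Jacobi operator of $\Cone$.

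For a solution $u$, define the rescaled energy measures $\mu_R(D)=R^{1-n}\E(u;RD)$. We say that $\Cone$ is a \emph{multiplicity one blow-down} of $u$ if $\mu_{R_j}\rightharpoonup\sigma\mathcal H^{n-1}|_\Cone$ along some sequence $R_j\to\infty$.

\begin{theorem}\label{thm:classification}
For a bounded entire solution $u$ of \eqref{eq:AC}, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u=\pm U_a(\cdot-x_0)$ for some $a\in\R$ and $x_0\in\R^n$.
\item $\Cone$ is a multiplicity one blow-down of $u$.
\item $u$ is a global minimizer, and $u(R_j\,\cdot)\to\pm\sgn t$ in $L^1_{\mathrm{loc}}$ for some $R_j\to\infty$.
\item For some $t_0>0$ and one choice of sign, $\pm tu>0$ on $\{|t|>t_0\}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:invariant}
The nonconstant bounded $O(m)\times O(m)$-invariant global minimizers are exactly the functions $\pm U_a$.
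\end{corollary}

The range $m\ge4$ is optimal by Savin's theorem. Multiplicity one cannot be dropped, since there are solutions with two layers that diverge logarithmically from $\Cone$ \cite{AKR}. Our construction uses the reflection symmetry of $\Cone$, and we make no claim about other minimizing cones.

\subsection*{Method of the proof}
We use the odd and even parts
\[
S=\frac{u-u^*}2,\qquad T=\frac{u+u^*}2.
\]
The idea of treating them as a cooperative system, and of proving that both are monotone in $\rho$ and $t$, comes from \cite[Section 5]{LS}, which builds on \cite{CT10,Cabre}. Our main new observation is that this monotonicity alone implies \eqref{eq:hardy}, with no assumption at infinity. Cabr\'e \cite{Cabre} proved stability by means of a supersolution that is linear in $\nabla u$. We use instead a vector field that depends nonlinearly on the gradient, and we apply it to $S$ and to $T$ separately.

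On a ball with boundary values $H(t-\eps)$, the monotone functions form a convex set that is preserved by a standard iteration for \eqref{eq:AC}. By \eqref{eq:hardy} every fixed point is attracting, so by connectedness there is only one. This gives a foliation over each ball, and Harnack's inequality carries it to $\R^n$. The leaves are minimizers by the usual sliding argument; compare \cite{AAC}.

For the classification, we follow the strategy of Simon and Solomon \cite{SS} and the integrability argument of Allard and Almgren \cite{AA}. See \cite{ERZ} for a related program in the one-phase problem, and \cite{FFS} for improvement of flatness in annuli. The key step is that normalized differences of two solutions converge to Jacobi fields of the cone, even when they are much smaller than the width of the layer. We prove this in level set coordinates, as in the harmonic approximation of Wang \cite{Wang}. Inequality \eqref{eq:hardy} then forces distinct leaves to separate at the slow rate $\rho^{-\alpha}$, which allows us to compare an arbitrary solution with the leaves.

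We do not use the main theorem of \cite{LS}. The existence theorem of \cite{LWW} is used only to show that every real number is the coefficient of some leaf.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects known results. We prove the Hardy inequality in Section~\ref{sec:hardy} and construct the foliation in Section~\ref{sec:foliation}. Section~\ref{sec:linear} linearizes the equation at infinity, and Section~\ref{sec:refined} derives the resulting decay estimates. The main theorems are proved in Section~\ref{sec:main}. Appendix~\ref{app:pointwise} contains the computation behind \eqref{eq:hardy}.

\subsection*{Notation}
\begin{itemize}
\item[-] $N=n-2\ge6$ and $G=O(m)\times O(m)$. \emph{Invariant} means $G$-invariant.
\item[-] $\Omega=\{0<t<\rho\}\subset\R^n$ and $\Omega_L=\Omega\cap B_L$.
\item[-] $f^o=(f-f^*)/2$ and $f^e=(f+f^*)/2$. Thus $S=u^o$ and $T=u^e$.
\item[-] $\mathcal L_u=-\Delta+3u^2-1$, $\ w_u=H^{-1}(u)$, and $\Gamma_u=\{|u|\le3/4\}$.
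\item[-] $C,c$ are positive constants that may change from line to line.
\end{itemize}

\section{Preliminary estimates}\label{sec:prelim}

Let $\omega=(\rho^2-t^2)^{m-1}$. For an invariant function $f$, on $\{rs>0\}$ we have
\begin{equation}\label{eq:laplacian}
\Delta f=f_{\rho\rho}+f_{tt}+Af_\rho+Bf_t,\qquad
A=\frac{\omega_\rho}\omega=\frac{N\rho}{\rho^2-t^2},\quad B=\frac{\omega_t}\omega=\frac{-Nt}{\rho^2-t^2}.
\end{equation}
Differentiating gives
\begin{equation}\label{eq:commutator}
\Delta f_\rho=(\Delta f)_\rho+Pf_\rho-Mf_t,\qquad
\Delta f_t=(\Delta f)_t+Pf_t-Mf_\rho,
\end{equation}
where
\[
P=\frac{N(\rho^2+t^2)}{(\rho^2-t^2)^2}=\frac N4\Bigl(\frac1{r^2}+\frac1{s^2}\Bigr),\qquad
M=\frac{2N\rho t}{(\rho^2-t^2)^2}.
\]
Note that $0\le M\le P$ in $\Omega$. Any two solutions of \eqref{eq:AC} satisfy
\begin{equation}\label{eq:difference}
\Delta(u-v)=(u^2+uv+v^2-1)(u-v).
\end{equation}

A nonconstant bounded entire solution takes values in $(-1,1)$. Modica \cite{Mo85,Mo89} proved that it satisfies $|\nabla u|^2\le2W(u)$ and that $R^{1-n}\E(u;B_R(x))$ is nondecreasing in $R$. The gradient bound is equivalent to each of the inequalities
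\begin{equation}\label{eq:modica}
|\nabla w_u|\le1,\qquad \mathcal L_u(1-u^2)\le0.
\end{equation}
We use these facts together with the following results of Hutchinson and Tonegawa \cite[Theorems 1 and 2]{HT} and of Wang \cite[Theorem 9.1 and Section 11]{Wang}.

\begin{theorem}\label{thm:known}
Let $u$ be a nonconstant bounded entire solution with $\E(u;B_R)\le CR^{n-1}$, and let $R_j\to\infty$. After passing to a subsequence, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_{R_j}\rightharpoonup\sigma\|V\|$ for a nonzero stationary integral cone $V$. The sets $\Gamma_u/R_j$ converge to $\operatorname{spt}V$ locally in the Hausdorff sense, and $u(R_j\,\cdot)$ converges locally uniformly to $1$ or $-1$ on each component of the complement.
\item If $u$ is a global minimizer, then $V$ is the boundary of the limiting positive phase, with multiplicity one.
\item Suppose that $V$ is a smooth hypersurface of multiplicity one near $y$. Then, near $y$ and for large $j$, each set $\{u(R_j\,\cdot)=c\}$ with $|c|\le3/4$ is a single graph. These graphs converge to $V$ in $C^1$, uniformly in $c$.
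\item If $\E(u;B_R)\le\sigma|B_1^{n-1}|R^{n-1}$ for all $R$, then $u=H(e\cdot x+c)$ for some unit vector $e$ and some $c\in\R$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:decay}
If $\psi$ is smooth on $\overline B_d(x_0)$ and $\Delta\psi\ge\psi/2$ on $\{\psi>0\}$, then $\psi(x_0)\le Ce^{-cd}\sup\psi_+$, with dimensional constants.
\end{lemma}

\begin{proof}
Compare $\psi$ on $\{\psi>0\}$ with a multiple of $\sum_i\cosh\bigl((x-x_0)_i/2\bigr)$.
\end{proof}

\begin{lemma}\label{lem:slab}
Let $u$ be a bounded entire solution with $tu>0$ on $\{|t|>t_0\}$. Then $|u-\sgn t|+|\nabla u|\le Ce^{-c|t|}$. If $y_j\in\Cone$, $|y_j|\to\infty$, and $\nabla t(y_j)\to e$, then a subsequence of $u(y_j+\cdot)$ converges to $H(e\cdot x+c)$ for some $|c|\le t_0$. Consequently $\mu_R\rightharpoonup\sigma\mathcal H^{n-1}|_\Cone$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $u>0$ on $\overline B_d(x)$. Let $\varphi$ be the first Dirichlet eigenfunction of this ball, with maximum $1$ and eigenvalue $C/d^2$. Then $\eps\varphi$ is a subsolution as long as $\eps^2\le1-C/d^2$. Increasing $\eps$ from zero and using the strong maximum principle, we get $u(x)^2\ge1-C/d^2$. Hence $u\to\pm1$ uniformly as $t\to\pm\infty$, and Lemma~\ref{lem:decay}, applied to $1\mp u$, gives the exponential bound.

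Any limit of $u(y_j+\cdot)$ therefore tends to $\pm1$ uniformly as $e\cdot x\to\pm\infty$. By the solution of the Gibbons conjecture \cite{BBG,BHM,Farina}, such a solution equals $H(e\cdot x+c)$. Thus the energy on each segment normal to $\Cone$ tends to $\sigma$, uniformly as $\rho\to\infty$. This gives the last assertion.
\end{proof}

A \emph{Jacobi field} is a solution of $\Delta_\Cone\xi+N|y|^{-2}\xi=0$ on $\Cone\setminus\{0\}$. The following facts are classical; see \cite{SS}.

\begin{lemma}\label{lem:jacobi}
A Jacobi field with $|\xi|\le C\max\{|y|^{d_1},|y|^{d_2}\}$, where $d_1\le d_2$, is a finite sum of homogeneous Jacobi fields with degrees in $[d_1,d_2]$. There is $d_*>1$ such that the only degrees in $(-\beta,d_*)$ are $-\alpha$, $0$, and $1$. The corresponding fields are the multiples of $|y|^{-\alpha}$ and the normal components of translations and rotations. A Killing field of $\R^n$ that is tangent to an open piece of $\Cone$ belongs to the Lie algebra of $G$.
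\end{lemma}

\begin{proof}
Expand $\xi$ in products of spherical harmonics of degrees $i$ in $\theta_1$ and $j$ in $\theta_2$. Each coefficient is a combination of the two powers $|y|^d$ with
\[
d^2+(n-3)d+N=2i(i+m-2)+2j(j+m-2).
\]
The roots are $-\alpha,-\beta$ for $i=j=0$. They are $0,3-n$ for $i+j=1$, and $1,2-n$ for $i=j=1$. All other roots lie outside $[2-n,1]$. Finally, modulo the Lie algebra of $G$, a Killing field has the form $(Ex''+b',-E^{\mathsf T}x'+b'')$. Its normal component is $|y|\,\theta_1\cdot E\theta_2+(b'\cdot\theta_1-b''\cdot\theta_2)/\sqrt2$.
\end{proof}

\section{A Hardy inequality for monotone solutions}\label{sec:hardy}

In this section we show that monotonicity of the odd and even parts implies strict stability.

\begin{definition}
An invariant function $u\in C(\overline B_L)$ is \emph{monotone} if, in $\Omega_L$, we have $T\le0$ and both $S$ and $T$ are nondecreasing in $\rho$ and in $t$.
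\end{definition}

The next lemma is proved in Appendix~\ref{app:pointwise}. It does not involve \eqref{eq:AC}.

\begin{lemma}\label{lem:pointwise}
Let $f$ be smooth and invariant in $\Omega_L$, with $f_t>0$ and $f_\rho\ge0$. Set $z=t/\rho$, $y=f_\rho/f_t$, $\xi=zy$, $X=\partial_t+4z\partial_\rho$, and
\[
Z_f=\nabla\log f_t+\frac{5z}{2(1+4\xi)}\nabla y
-\frac{5(1+2\xi)}{2\rho(1+4\xi)^2}(\nabla\rho-y\nabla t).
\]
Then
\begin{equation}\label{eq:pointwise}
-\dv Z_f-|Z_f|^2+\frac38\frac{(\Delta f)_t}{f_t}+\frac58\frac{X(\Delta f)}{Xf}\ge\frac1{4\rho^2}.
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:hardy}
Let $u$ be a monotone solution of \eqref{eq:AC} in $B_L$ with $S\not\equiv0$. Then \eqref{eq:hardy} holds for every $\psi\in C_c^\infty(B_L)$.
\end{proposition}

\begin{proof}
Put $q=3(S^2+T^2)-1$ and $\kappa=-6ST$, so that $3u^2-1=q-\kappa$. Since $S=0$ on $\Cone$, we have $S\ge0$ and $\kappa\ge0$ in $\Omega_L$. The equations $\Delta S=S^3+3ST^2-S$ and $\Delta T=T^3+3S^2T-T$ give
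\begin{equation}\label{eq:system}
\nabla\Delta S=q\nabla S-\kappa\nabla T,\qquad \nabla\Delta T=q\nabla T-\kappa\nabla S.
\end{equation}
By \eqref{eq:commutator},
\[
(-\Delta+q+P)S_t=MS_\rho+\kappa T_t,\qquad (-\Delta+q+P)T_t=MT_\rho+\kappa S_t.
\]
Both right-hand sides are nonnegative in $\Omega_L$, and the first is even in $t$. The strong maximum principle gives $S_t>0$ in $B_L\cap\{rs>0\}$. It also shows that either $T_t>0$ in $\Omega_L$ or $\kappa\equiv0$.

Suppose first that $T_t>0$. By \eqref{eq:pointwise} and \eqref{eq:system},
\begin{equation}\label{eq:two-fields}
q-\dv Z_f-|Z_f|^2\ge\frac1{4\rho^2}+\kappa\vartheta_f\qquad\text{for }f=S,T,
\end{equation}
where
\[
\vartheta_S=\frac38\frac{T_t}{S_t}+\frac58\frac{XT}{XS},\qquad
\vartheta_T=\frac38\frac{S_t}{T_t}+\frac58\frac{XS}{XT}.
\]
The Cauchy--Schwarz inequality gives $\vartheta_S\vartheta_T\ge1$.

Replacing $\psi$ by its root mean square over $G$ does not increase the Dirichlet integral and preserves the other terms in \eqref{eq:hardy}. We may thus take $\psi$ Lipschitz and invariant. The set $\{rs=0\}$ has codimension $m>2$, and $\psi^o=0$ on $\Cone$. By approximation in $H^1$, we may therefore assume that $\psi$ vanishes near $\{rs=0\}$ and that $\psi^o$ vanishes near $\Cone$.

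Since $S$ is odd, $Z_S\cdot\nabla t=0$ on $\Cone$. Hence, for $(\varphi,Z)=(\psi^e,Z_S)$ and for $(\varphi,Z)=(\psi^o,Z_T)$, integration by parts gives
\[
\int_\Omega|\nabla\varphi|^2\ge\int_\Omega\bigl(2\varphi\nabla\varphi\cdot Z-\varphi^2|Z|^2\bigr)
=\int_\Omega\varphi^2\bigl(-\dv Z-|Z|^2\bigr).
\]
By parity, one half of the left-hand side of \eqref{eq:hardy} equals
\[
\int_\Omega\Bigl(|\nabla\psi^e|^2+|\nabla\psi^o|^2+q\bigl((\psi^e)^2+(\psi^o)^2\bigr)-2\kappa\psi^e\psi^o\Bigr).
\]
By \eqref{eq:two-fields}, this is at least
\[
\int_\Omega\frac{(\psi^e)^2+(\psi^o)^2}{4\rho^2}
+\int_\Omega\kappa\bigl(\vartheta_S(\psi^e)^2+\vartheta_T(\psi^o)^2-2\psi^e\psi^o\bigr).
\]
The last integrand is nonnegative, which proves \eqref{eq:hardy}. If $\kappa\equiv0$, the same argument applies with $Z_S$ used for both $\psi^e$ and $\psi^o$.
\end{proof}

\section{Construction of the foliation}\label{sec:foliation}

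We first work in a fixed ball $B_L$. For $\eps\ge0$, let $g_\eps=H(t-\eps)$. This function is monotone, because $g_\eps^e\le0$ and $h(t-\eps)\ge h(t+\eps)$ for $t\ge0$. Define
\[
\K_\eps=\{u\in C(\overline B_L)\cap H^1(B_L):\ u\text{ is monotone},\ |u|\le1,\ u=g_\eps\text{ on }\partial B_L\}.
\]
This is a closed convex set containing $g_\eps$. Let $\mathcal N(u)=3u-u^3$, and let $v=\Phi(u)$ solve
\[
(-\Delta+2)v=\mathcal N(u)\quad\text{in }B_L,\qquad v=g_\eps\quad\text{on }\partial B_L.
\]
The fixed points of $\Phi$ solve \eqref{eq:AC}.

\begin{lemma}\label{lem:invariance}
The map $\Phi$ sends $\K_\eps$ into itself.
\end{lemma}

\begin{proof}
Let $u\in\K_\eps$, $v=\Phi(u)$, and $g=g_\eps$. The function $v$ is continuous and invariant, and $|v|\le1$ since $|\mathcal N(u)|\le2$. We have $|D^2\rho|^2+|D^2t|^2\le CP$, and Hardy's inequality in $\R^m$ gives
\begin{equation}\label{eq:axis}
\int_{B_L}P\psi^2\le C\|\psi\|_{H^1(B_L)}^2.
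\end{equation}
Hence $g,v\in H^2(B_L)$ and $v_\rho,v_t\in H^1(B_L)$. Also, $v$ is $C^1$ on $\overline B_L\cap\{rs>0\}$.

Moving to $\partial B_L$ in the direction of increasing $\rho$, we see that $0\le S\le g^o$ and $T\le g^e\le0$ in $\Omega_L$. The odd and even parts of $\mathcal N(u)$ are
\[
3S-S^3-3ST^2\qquad\text{and}\qquad 3T-T^3-3S^2T.
\]
Their partial derivatives in $S$ and $T$ are $3-3(S^2+T^2)$ and $-6ST$. Both are nonnegative on the triangle $\{T\le0\le S,\ S-T\le1\}$, which contains the values of $(S,T)$ and of $(g^o,g^e)$ on $\Omega_L$.

Let $(f,\bar f,F)$ denote either the odd parts or the even parts of $(v,g,\mathcal N(u))$. By the preceding remarks, $F_\rho,F_t\ge0$ in $\Omega_L$. Since $(-\Delta+2)g=\mathcal N(g)-Bg_t$, they also give
\[
(-\Delta+2)\bar f\ge F-B\bar f_t\ge F=(-\Delta+2)f\qquad\text{in }\Omega_L.
\]
On $\Cone$, the difference $f-\bar f$ satisfies a homogeneous Dirichlet or Neumann condition, according to its parity. The weak maximum principle yields $f\le\bar f$ in $\Omega_L$. In particular, $v^e\le0$. Moreover, on $\Omega\cap\partial B_L$ the vector $\nabla(f-\bar f)$ is a nonnegative multiple of $x=\rho\nabla\rho+t\nabla t$. Thus $f_\rho,f_t\ge0$ there.

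By \eqref{eq:commutator},
\[
(-\Delta+2+P)f_\rho-Mf_t=F_\rho,\qquad (-\Delta+2+P)f_t-Mf_\rho=F_t.
\]
By \eqref{eq:axis} and density, these equations may be tested against any element of $H^1_0(B_L)$. Let $p_1=(f_\rho)_-$ and $p_2=(f_t)_-$ in $\Omega_L$, extended with the parities of $f_\rho$ and $f_t$. They belong to $H^1_0(B_L)$. Testing and adding, we obtain
\[
\int_{\Omega_L}\bigl(|\nabla p_1|^2+|\nabla p_2|^2+(2+P)(p_1^2+p_2^2)-2Mp_1p_2\bigr)\le0.
\]
Since $M\le P$, we conclude that $p_1=p_2=0$. Hence $v$ is monotone.
\end{proof}

\begin{lemma}\label{lem:unique}
The map $\Phi$ has exactly one fixed point $u_\eps$ in $\K_\eps$, and every orbit converges to it.
\end{lemma}

\begin{proof}
The estimate $\|\Phi(u)-\Phi(\tilde u)\|_{C^{1,1/2}}\le C\|u-\tilde u\|_\infty$ shows that $\Phi$ is continuous and has relatively compact image. Write the energy density as $\frac12|\nabla u|^2+u^2-(u^2-W(u))$. The function $u^2-W(u)$ has derivative $\mathcal N(u)$, so it is convex on $[-1,1]$. It follows that
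\[
\E(u;B_L)-\E(\Phi(u);B_L)\ge\int_{B_L}|u-\Phi(u)|^2.
\]
Hence every orbit accumulates at a fixed point.

We claim that every fixed point $u\in\K_\eps$ is attracting. By Proposition~\ref{prop:hardy}, the first Dirichlet eigenvalue of $\mathcal L_u$ in $B_L$ is positive. The solution of $\mathcal L_u\varphi=1$ with $\varphi=1$ on $\partial B_L$ is therefore positive on $\overline B_L$. It satisfies $(-\Delta+2)\varphi=\mathcal N'(u)\varphi+1$, with $\mathcal N'(u)\ge0$. Thus there is $\vartheta<1$ such that, for small $\delta$ and $|\tilde u-u|\le\delta\varphi$,
\[
|\mathcal N(\tilde u)-\mathcal N(u)|\le\delta\bigl(\mathcal N'(u)\varphi+C\delta\bigr)\le\vartheta\delta(-\Delta+2)\varphi.
\]
Hence $|\Phi(\tilde u)-u|\le\vartheta\delta\varphi$, which proves the claim.

The basins of attraction of the fixed points are therefore disjoint open sets that cover $\K_\eps$. Since $\K_\eps$ is connected, there is exactly one.
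\end{proof}

\begin{proposition}\label{prop:leaves}
There are invariant global minimizers $V_\lambda$, $\lambda\in[-1,1]$, with $V_\lambda(0)=\lambda$, $V_{\pm1}\equiv\pm1$, and $V_{-\lambda}=-V_\lambda^*$, such that for every $R$,
\begin{equation}\label{eq:bilipschitz}
C_R^{-1}(\mu-\lambda)\le V_\mu-V_\lambda\le C_R(\mu-\lambda)\quad\text{in }B_R\qquad(\lambda<\mu).
\end{equation}
Each $V_\lambda$ satisfies \eqref{eq:hardy}, and $V_0$ is saddle-shaped.
\end{proposition}

\begin{proof}
Fix $L$. By compactness and Lemma~\ref{lem:unique}, the map $\eps\mapsto u_\eps$ is continuous into $C(\overline B_L)$. For $\eps'$ near $\eps$, the difference $u_\eps-u_{\eps'}$ solves \eqref{eq:difference} with a coefficient uniformly close to $3u_\eps^2-1$. By Proposition~\ref{prop:hardy}, the maximum principle applies to this equation. Since $g_\eps$ is strictly decreasing in $\eps$, so is $u_\eps$. Also,
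\[
u_\eps=2u_\eps^e-u_\eps^*\le2g_\eps^e+1\to-1\qquad\text{uniformly as }\eps\to\infty.
\]
The orbit of $g_0$ consists of odd functions, so $u_0$ is odd. Set $u_\eps=-u_{-\eps}^*$ for $\eps<0$. We obtain a continuous, strictly decreasing family of solutions, with boundary values $H(t-\eps)$ and uniform limits $\mp1$ as $\eps\to\pm\infty$.

Let $v$ minimize $\E(\cdot\,;B_L)$ with the boundary values of $u_\eps$. Then $v\in C(\overline B_L)$ and $|v|<1$. Let $\eps'$ be the largest number with $v\le u_{\eps'}$. If $\eps'<\eps$, the two functions touch at an interior point and differ on the boundary, which contradicts the strong maximum principle. Thus $v\le u_\eps$, and likewise $v\ge u_\eps$. So $u_\eps$ is a minimizer in $B_L$.

Now label the family by its value $\lambda$ at the origin, and adjoin the constants $\pm1$. Harnack's inequality for \eqref{eq:difference} gives \eqref{eq:bilipschitz} for $L\ge2R$, with $C_R$ independent of $L$. By the Arzel\`a--Ascoli theorem, the families converge locally uniformly in $(x,\lambda)$ along a sequence $L\to\infty$. Minimality, the symmetries, \eqref{eq:bilipschitz}, and \eqref{eq:hardy} pass to the limit.

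Finally, $V_0$ is odd and nonnegative on $\{t>0\}$. It is not identically zero, because $0$ is unstable. Hence it is positive on $\{t>0\}$.
\end{proof}

We call the $V_\lambda$ with $|\lambda|<1$ the \emph{leaves}. They are nonconstant.

\section{Linearization at infinity}\label{sec:linear}

In this section we compare solutions, not necessarily invariant, whose layers are close to the same cone.

\begin{definition}
Let $\Cone'$ be a rotated copy of $\Cone$, with a continuous unit normal $\nu$ away from the origin. Let $u_j:\R^n\to(-1,1)$ be solutions, and let $R_j\to\infty$. We write $(u_j,R_j)\to(\Cone',\nu)$ if $\Gamma_{u_j}/R_j\to\Cone'$ locally in the Hausdorff sense, and
\[
\nabla w_{u_j}(x_j)\to\nu(y)\qquad\text{whenever }x_j/R_j\to y\in\Cone'\setminus\{0\}.
\]
\end{definition}

\begin{lemma}\label{lem:blowdown}
Suppose that $\Cone$ is a multiplicity one blow-down of a bounded entire solution $u$. Then every sequence $R_j\to\infty$ has a subsequence along which $(u,R_j)\to(\Cone',\nu)$ for some $(\Cone',\nu)$. The normal $\nu$ points from the side where $u(R_j\,\cdot)\to-1$ to the side where $u(R_j\,\cdot)\to1$.
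\end{lemma}

\begin{proof}
\textbf{STEP 1:} Every blow-down is a rotated Simons cone.

By the monotonicity formula, $\E(u;B_R)\le CR^{n-1}$, so Theorem~\ref{thm:known} applies. The set of limits of $\mu_R$ as $R\to\infty$ is connected. The rotated copies of $\sigma\mathcal H^{n-1}|_\Cone$ form a nonempty closed subset of it, and we show that this subset is open.

Suppose that stationary integral cones converge to $\Cone$. By Allard's theorem, their links are graphs over the link of $\Cone$ that tend smoothly to zero. After small rotations, the graphing functions are orthogonal to the normal components of all rotations. If they were nonzero, their normalizations would subconverge to a nonzero Jacobi field of degree one with the same orthogonality. This contradicts Lemma~\ref{lem:jacobi}.

We may therefore assume that $\mu_{R_j}\rightharpoonup\sigma\mathcal H^{n-1}|_{\Cone'}$. Write $w=w_u$, and let $x_j/R_j\to y\in\Cone'\setminus\{0\}$.

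\medskip
\textbf{STEP 2:} The gradients converge if $x_j\in\Gamma_u$.

The density of $\Cone'$ at $y$ is one. By the monotonicity formula, any limit of $u(x_j+\cdot)$ satisfies the energy bound in Theorem~\ref{thm:known}(iv). Such a limit is nonconstant, so it is a planar layer. Hence $|\nabla w(x_j)|\to1$. By Theorem~\ref{thm:known}(iii), the level sets near $R_jy$ are single graphs whose tangent planes converge. Since $\nabla u\ne0$ on them, $u(R_j\,\cdot)$ has opposite limits on the two sides of $\Cone'$, and $\nabla w(x_j)\to\nu(y)$.

\medskip
\textbf{STEP 3:} The gradients converge for general $x_j$.

Fix $\eps\in(0,1)$ and set
\[
\psi=(1-\eps)\frac{1-u^2}{\sqrt2}-\nu(y)\cdot\nabla u=h(w)\bigl(1-\eps-\nu(y)\cdot\nabla w\bigr).
\]
By Step 2, there is $\delta>0$ such that $\psi\le0$ on $\Gamma_u\cap B_{\delta R_j}(x_j)$ for large $j$. By \eqref{eq:modica} we have $\mathcal L_u\psi\le0$, and $3u^2-1>1/2$ off $\Gamma_u$. Lemma~\ref{lem:decay} gives $\psi(x_j)\le Ce^{-c\delta R_j}$.

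On the other hand, $|w(x_j)|\le C+\dist(x_j,\Gamma_u)=o(R_j)$, so $h(w(x_j))\ge e^{-o(R_j)}$. Thus $\nu(y)\cdot\nabla w(x_j)\ge1-\eps-o(1)$. Since $|\nabla w|\le1$ and $\eps$ is arbitrary, $\nabla w(x_j)\to\nu(y)$.
\end{proof}

\begin{proposition}\label{prop:linear}
Suppose that $(u_j,R_j)$ and $(v_j,R_j)$ both converge to $(\Cone',\nu)$. Let $\delta_j\ge R_j^{-K}$ for some fixed $K>0$, and put $D_j=(w_{u_j}-w_{v_j})/\delta_j$. Assume that
\[
\limsup_{j\to\infty}\ \sup_{\Gamma_{u_j}\cap R_jE}|D_j|<\infty\qquad\text{for every compact }E\subset\R^n\setminus\{0\}.
\]
Then there is a Jacobi field $\xi$ on $\Cone'$ such that, along a subsequence, $D_j(x_j)\to\xi(y)$ whenever $x_j\in\Gamma_{u_j}$ and $x_j/R_j\to y\ne0$.
\end{proposition}

\begin{proof}
By a diagonal argument, it suffices to work near one point of $\Cone'\setminus\{0\}$. Choose orthonormal coordinates $x=(\bar x,x_n)$ in which $\Cone'$ is locally the graph of a smooth function $\phi$ over a disc $\mathsf B\subset\R^{n-1}$, with $\nu_n\ge1/2$. We shrink $\mathsf B$ when necessary and often omit the index $j$. Put
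\[
\ell=\sqrt R,\qquad I_\ell=[-\ell,\ell],\qquad I=H^{-1}([-3/4,3/4]).
\]

\textbf{STEP 1:} The equation in level set coordinates.

Let $\eta_j\to0$ sufficiently slowly. In the $\eta_jR$-neighborhood of the dilated graph, $\nabla w_u-\nu$ and $\nabla w_v-\nu$ tend uniformly to zero. On the dilated graph itself, $w_u$ and $w_v$ are $o(\eta_jR)$, by \eqref{eq:modica} and the Hausdorff convergence. Therefore, for $\tau\in I_\ell$, the sets $\{w_u=\tau\}$ and $\{w_v=\tau\}$ in this neighborhood are graphs $x_n=f(\bar x,\tau)$ and $x_n=\tilde f(\bar x,\tau)$. The graphs of $f$ with $\tau\in I$ locally make up $\Gamma_u$. Uniformly on $R\mathsf B\times I_\ell$, we have
\begin{gather}
Df,\ D\tilde f=\bigl(\nabla\phi,\sqrt{1+|\nabla\phi|^2}\bigr)(\bar x/R)+o(1),\label{eq:slopes}\\
(w_u-w_v)(\bar x,f)=(\nu_n+o(1))(\tilde f-f).\label{eq:heights}
\end{gather}

In the variables $(\bar x,\tau)$, the energy is $\int h(\tau)^2\Lambda(Df)$, where
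\[
\Lambda(p,q)=\frac12\Bigl(q+\frac{1+|p|^2}q\Bigr),\qquad p\in\R^{n-1},\ q>0.
\]
Hence $f$ and $\tilde f$ both solve $\dv(h^2D\Lambda(Df))=0$. The Hessian of $\Lambda$ is positive definite. Define
\[
z_j(\bar y,\tau)=\frac{(\tilde f-f)(R\bar y,\tau)}{\delta_j},\qquad \nabla_R=(\nabla_{\bar y},R\partial_\tau),
\]
and note the crude bound
\begin{equation}\label{eq:crude}
|z_j|+|\nabla_Rz_j|\le CR^{K+1}.
\end{equation}
Subtract the two equations. For every Lipschitz $\zeta$ that vanishes near $\partial\mathsf B\times I_\ell$, we get
\begin{equation}\label{eq:weak}
\Bigl|\int_{\mathsf B\times I_\ell}h^2\,\mathbf A_j\nabla_Rz_j\cdot\nabla_R\zeta\Bigr|\le e^{-2\ell}\sup|\zeta|.
\end{equation}
The right-hand side bounds the flux through $\tau=\pm\ell$, by \eqref{eq:crude} and $h(\ell)^2\le Ce^{-2\sqrt2\ell}$. By \eqref{eq:slopes}, the symmetric matrices $\mathbf A_j$ converge uniformly to $\mathbf A(\bar y)=D^2\Lambda(\nabla\phi,\sqrt{1+|\nabla\phi|^2})$. By \eqref{eq:heights} and the hypothesis, $z_j$ is bounded on $\mathsf B\times I$.

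\medskip
\textbf{STEP 2:} A Caccioppoli inequality.

Let $K'=n(K+1)+1$, and let $\psi=(\pm z_j-k)_+$ with $k$ in a bounded set. We claim that, for concentric discs $\mathsf B_a\subset\mathsf B_b\subset\mathsf B$ with $b-a\ge R^{-1/2}$,
\begin{equation}\label{eq:caccioppoli}
\mathcal D(a):=\int_{\mathsf B_a\times I_\ell}h^2|\nabla_R\psi|^2\le\frac C{(b-a)^2}\int_{\mathsf B_b\times I}\psi^2+R^{-K'}.
\end{equation}
Since $\int_\tau^\ell h^2\le Ch(\tau)^2$ for $0\le\tau\le\ell$, integration by parts in $\tau$ gives
\[
\int_{I_\ell}h^2\psi^2\,d\tau\le C\int_I\psi^2\,d\tau+C\int_{I_\ell}h^2\psi_\tau^2\,d\tau,
\]
with $C$ independent of $\ell$. Take $\zeta=\chi(\bar y)^2\psi$ in \eqref{eq:weak}, where $\chi$ is a cutoff. We obtain
\[
\mathcal D(a)\le\frac C{(b-a)^2}\int_{\mathsf B_b\times I}\psi^2+\frac C{R^2(b-a)^2}\mathcal D(b)+e^{-\ell}.
\]
Apply this on each of a fixed large number of equal subintervals of $[a,b]$. Each application gains a factor $C/R$ in front of $\mathcal D$. Together with \eqref{eq:crude}, this proves \eqref{eq:caccioppoli}.

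\medskip
\textbf{STEP 3:} The limit equation.

By \eqref{eq:caccioppoli} with $k=0$, the functions $\mathbf 1_{I_\ell}\nabla_Rz_j$ are bounded in $L^2(h^2d\bar y\,d\tau)$. Along a subsequence, $z_j$ converges in $L^2_{\mathrm{loc}}(\mathsf B\times\R)$ to a function $z(\bar y)$ independent of $\tau$, and $\mathbf 1_{I_\ell}\nabla_Rz_j\rightharpoonup(\nabla z,\hat z)$ for some $\hat z$.

In \eqref{eq:weak}, take $\zeta=R^{-1}\chi(\bar y)\int_0^\tau\vartheta$, with arbitrary test functions $\chi$ and $\vartheta$. This shows that the last component of $\mathbf A(\nabla z,\hat z)$ vanishes. Taking $\zeta=\chi(\bar y)$ then gives $\dv(\mathbf A'\nabla z)=0$, where $\mathbf A'=\Lambda_{pp}-\Lambda_{pq}\otimes\Lambda_{pq}/\Lambda_{qq}$.

Now $\min_q\Lambda(p,q)=\sqrt{1+|p|^2}$, and the minimum is attained at $q=\sqrt{1+|p|^2}$. Hence $\mathbf A'$ is the Hessian of $\sqrt{1+|p|^2}$ at $p=\nabla\phi$. Thus $z$ solves the linearized minimal surface equation, and $\xi=\nu_nz$ is a smooth Jacobi field.

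\medskip
\textbf{STEP 4:} Uniform convergence.

We use De Giorgi's iteration. Fix $\bar y_0\in\mathsf B$ and $\eps>0$. Choose $a>0$ so that $z<z(\bar y_0)+\eps$ on the disc $\mathsf B_{2a}$ centered at $\bar y_0$. Set
\[
k_i=z(\bar y_0)+(2-2^{-i})\eps,\qquad a_i=(1+2^{-i})a,\qquad Y_i=\int_{\mathsf B_{a_i}\times I}(z_j-k_i)_+^2.
\]
Then $Y_0\to0$ as $j\to\infty$. The Sobolev inequality on $\mathsf B_{a_{i+1}}\times I$, Chebyshev's inequality, and \eqref{eq:caccioppoli} give
\[
Y_{i+1}\le C16^iY_i^{1+2/n}\qquad\text{as long as }2^i\le R^{1/3}\text{ and }Y_i>R^{-K'}.
\]
For large $j$, induction gives $Y_i\le2^{-4K'i}Y_0$ up to the first index at which one of these two conditions fails. In either case $Y_i\le R^{-K'}$ at that index.

If $z_j>z(\bar y_0)+3\eps$ at some point of $\mathsf B_{a/2}\times I$, then \eqref{eq:crude} would give $Y_i\ge cR^{-n(K+1)}$ for all $i$. This is impossible for large $j$. The same argument applies to $-z_j$. Hence $z_j\to z$ locally uniformly on $\mathsf B\times I$, and \eqref{eq:heights} completes the proof.
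\end{proof}

\section{Refined profiles}\label{sec:refined}

We first remove the modes generated by rotations and translations. We then show that the leaves are distinguished by the slow mode.

\begin{definition}
A solution $u:\R^n\to(-1,1)$ is \emph{centered} if $u-H(t)\to0$ uniformly as $|x|\to\infty$, and $u-V_0=O(|x|^{-1})$ on $\Gamma_u$.
\end{definition}

By Lemma~\ref{lem:slab}, $V_0$ is centered. By the same lemma and \eqref{eq:modica}, the function $w_0=w_{V_0}$ satisfies
\begin{equation}\label{eq:w0}
c|t|-C\le|w_0|\le|t|.
\end{equation}
By Lemmas~\ref{lem:slab} and~\ref{lem:blowdown}, a centered solution satisfies $(u,R_j)\to(\Cone,\nabla t)$ for every $R_j\to\infty$. Below we write $\Gamma^k=\Gamma_u\cap\{2^{k-1}\le|x|\le2^{k+1}\}$ for $k\ge k_0$, where $k_0$ is large.

\begin{proposition}\label{prop:center}
If $\Cone$ is a multiplicity one blow-down of a bounded entire solution $u$, then $u(\cdot+x_0)$ or $-u(\cdot+x_0)$ is centered for some $x_0\in\R^n$.
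\end{proposition}

\begin{proof}
Write $w=w_u$. Call an isometry $g$ of $\R^n$ \emph{$k$-admissible} if $|g(0)|\le2^k$ and $\nabla w\cdot\nabla(w_0\circ g)\ge0$ on $\Gamma^k$. These isometries form a compact set. Put
\[
E_k=\min_{g\ k\text{-admissible}}\ \max_{\Gamma^k}|w-w_0\circ g|,
\]
and let $g_k$ attain the minimum.

\medskip
\textbf{STEP 1:} The best approximations converge to the same cone as $u$.

Consider any subsequence along which $(u,2^k)\to(\Cone',\nu)$. A linear isometry that takes $(\Cone',\nu)$ to $(\Cone,\nabla t)$ is $k$-admissible for large $k$. By Lemma~\ref{lem:blowdown} and \eqref{eq:w0}, it follows that $E_k$ is defined for all large $k$ and that $E_k=o(2^k)$.

By \eqref{eq:w0} again, any limit of $2^{-k}g_k(2^k\,\cdot)$ maps an annulus of $\Cone'$ into $\Cone$. It is therefore a linear isometry that maps $\Cone'$ onto $\Cone$. By admissibility, it takes $\nu$ to $\nabla t$. Thus $(V_0\circ g_k,2^k)\to(\Cone',\nu)$.

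\medskip
\textbf{STEP 2:} Comparison of consecutive scales.

For an affine map $F$, let $\|F\|_k$ be the root mean square of $|F|$ over $B_{2^k}$. Then
\begin{equation}\label{eq:norms}
\|F\|_i\le\max\{1,2^{i-k}\}\|F\|_k.
\end{equation}
We may compose each $g_k$ on the left with an element of $G$. Do this inductively so as to minimize $d_k=\|g_{k+1}-g_k\|_k$. The linear isometries that preserve $(\Cone,\nabla t)$ are the elements of $G$, so Step 1 gives $d_k=o(2^k)$. We claim that, for large $k$,
\begin{equation}\label{eq:chain}
d_k\le C(E_k+E_{k+1}).
\end{equation}
Otherwise $E_k+E_{k+1}=o(d_k)$ along a subsequence. After a fixed rotation, we may assume that $2^{-k}g_k(2^k\,\cdot)$ tends to the identity. Then $(g_{k+1}-g_k)(2^k\,\cdot)/d_k$ subconverges to a nonzero Killing field $Y$. By the minimality of $d_k$, this field is orthogonal in $L^2(B_1)$ to the Lie algebra of $G$. On $\Gamma^k\cap\Gamma^{k+1}$, the mean value theorem gives
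\[
w_0(g_{k+1}x)-w_0(g_kx)=d_k\bigl((Y\cdot\nabla t)(2^{-k}x)+o(1)\bigr).
\]
The left-hand side is $o(d_k)$, so $Y$ is tangent to an annulus of $\Cone$. This contradicts Lemma~\ref{lem:jacobi}.

\medskip
\textbf{STEP 3:} The sequence $2^kE_k$ is bounded.

Suppose not. For each $l$, let $k=k(l)\ge k_0$ maximize $2^{l-|k-l|}E_k$. The maximum exists because $E_k=o(2^k)$. As $l\to\infty$, we have $2^kE_k\to\infty$, and hence $k\to\infty$. Moreover, $E_i\le2^{|i-k|}E_k$ for all $i\ge k_0$. By \eqref{eq:norms} and \eqref{eq:chain}, $\|g_i-g_k\|_i\le C|i-k|2^{|i-k|}E_k$. Since $w_0$ is $1$-Lipschitz,
\[
|w-w_0\circ g_k|\le C(1+|i-k|)2^{|i-k|}E_k\qquad\text{on }\Gamma^i.
\]
Apply Proposition~\ref{prop:linear} to $u$ and $V_0\circ g_k$, with $R=2^k$ and $\delta=E_k$. The limit satisfies $|\xi|\le C(1+|\log|y||)\max\{|y|,|y|^{-1}\}$. Since $\alpha>1$, Lemma~\ref{lem:jacobi} gives $\xi=Y\cdot\nu$ for a Killing field $Y$.

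Let $\Theta_\tau$ be the flow of $Y$, and set $\tilde g_k(x)=g_k\bigl(2^k\Theta_{2^{-k}E_k}(2^{-k}x)\bigr)$. For large $l$ in the subsequence, $\tilde g_k$ is $k$-admissible. By the mean value theorem, $w-w_0\circ\tilde g_k=o(E_k)$ on $\Gamma^k$. This contradicts the definition of $E_k$.

\medskip
\textbf{STEP 4:} Conclusion.

By Step 3, \eqref{eq:norms}, and \eqref{eq:chain}, the $g_k$ converge to an isometry $g(x)=Q(x-x_0)$, and $\|g-g_k\|_k\le C2^{-k}$. Hence $w-w_0\circ g=O(|x|^{-1})$ on $\Gamma_u$. By \eqref{eq:w0}, the set $\Gamma_u$ lies within bounded distance of $g^{-1}(\Cone)$. Since $\Cone$ is a blow-down of $u$, we get $Q\Cone=\Cone$, and so $V_0\circ Q=\pm V_0$.

Replace $u$ by $\pm u(\cdot+x_0)$. Then $w-w_0=O(|x|^{-1})$ on $\Gamma_u$, and $\Gamma_u\subset\{|t|\le C\}$. By Lemma~\ref{lem:blowdown}, $u$ has opposite signs on the two sides of this slab. Lemma~\ref{lem:slab} shows that the limits of its translates along $\Cone$ have the form $\pm H(e\cdot x+c)$. Since $w-w_0\to0$ on $\Gamma_u$, the sign is positive and $c=0$. Hence $u$ is centered.
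\end{proof}

\begin{corollary}\label{cor:centered}
The cone $\Cone$ is a multiplicity one blow-down of every nonconstant bounded invariant global minimizer. Every leaf is centered.
\end{corollary}

\begin{proof}
Comparison with a function equal to $1$ in $B_{R-1}$ gives $\E(u;B_R)\le CR^{n-1}$. By Theorem~\ref{thm:known}, any blow-down is a nonzero invariant stationary cone of multiplicity one. In $\{rs>0\}$ it is a locally finite union of cones $\{s=cr\}$, and only $c=1$ gives a minimal cone. This proves the first assertion.

By Proposition~\ref{prop:center}, some $\pm V_\lambda(\cdot+x_0)$ is centered. The sign is positive because $V_\lambda$ and $V_0$ are ordered. Thus $V_\lambda(y)=H(-x_0\cdot\nabla t(y))+o(1)$ as $y\to\infty$ in $\Cone$. The left-hand side is even under $y\mapsto-y$, while $\nabla t$ is odd. Hence $x_0=0$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $u$ and $v$ be centered.
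\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\gamma>0$ and $u-v=O(|x|^{-\gamma})$ on $\Gamma_u$, then $|u-v|\le C|x|^{-\gamma}e^{-c|t|}$ in $\R^n$.
\item Let $0<\gamma_1<\gamma_2<\beta$ with $\gamma_1,\gamma_2\ne\alpha$, and suppose that $u-v=o(|x|^{-\gamma_1})$ on $\Gamma_u$. Then either $|u-v|\le C|x|^{-\gamma_2}e^{-c|t|}$, or else $\gamma_1<\alpha<\gamma_2$ and $u-v$ has one strict sign on $\Gamma_u$ outside a ball.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Outside $\Gamma_u$ and a large ball, the coefficient in \eqref{eq:difference} exceeds $1/2$. For large $|x_0|$, apply Lemma~\ref{lem:decay} in $B_{|x_0|/2}(x_0)$ to $\pm(u-v)-C|x_0|^{-\gamma}$. This gives $|u-v|\le C|x|^{-\gamma}$ everywhere. For large $|t(x_0)|$, apply it again to $\pm(u-v)$ in $B_{|t(x_0)|/2}(x_0)$.

(ii) Let $e_k=\max_{\Gamma^k}|w_u-w_v|$, which is comparable to $\max_{\Gamma^k}|u-v|$. If $2^{\gamma_2k}e_k$ is bounded, we conclude by (i). Otherwise, for each $l$, let $k=k(l)\ge k_0$ maximize
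\[
e_k\min\{2^{\gamma_2(k-l)},2^{\gamma_1(k-l)}\}.
\]
Then $2^{\gamma_2k}e_k\to\infty$ as $l\to\infty$. From any sequence of values of $l$, extract a subsequence along which $k-l$ tends to $-\infty$, tends to $+\infty$, or is constant. Proposition~\ref{prop:linear}, with $R=2^k$ and $\delta=e_k$, gives a nonzero Jacobi field $\xi$. In the three cases, $|\xi|$ is bounded by a multiple of
\[
|y|^{-\gamma_2},\qquad |y|^{-\gamma_1},\qquad \max\{|y|^{-\gamma_1},|y|^{-\gamma_2}\},
\]
respectively. By Lemma~\ref{lem:jacobi}, only the third case can occur, and then $\gamma_1<\alpha<\gamma_2$ and $\xi$ is a nonzero multiple of $|y|^{-\alpha}$. It follows that $u-v$ has one strict sign on $\Gamma^l$ for every large $l$. Consecutive sets $\Gamma^l$ overlap, so this sign does not depend on $l$.
\end{proof}

The next proposition is the reason why the family has no jumps.

\begin{proposition}\label{prop:separation}
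If $-1<\lambda<\mu<1$ and $\gamma>\alpha$, then $V_\mu-V_\lambda$ is not $O(|x|^{-\gamma})$ on $\Gamma_{V_\lambda}$.
\end{proposition}

\begin{proof}
Suppose that it is. Lemma~\ref{lem:dichotomy}(ii), with $\gamma_1$ slightly larger than $\alpha$, gives
\[
0<\phi:=V_\mu-V_\lambda\le C|x|^{-\gamma_2}e^{-c|t|}\qquad\text{for some }\gamma_2\in\Bigl(\frac{n-3}2,\beta\Bigr).
\]
This bound persists when $\mu$ is moved toward $\lambda$. By \eqref{eq:bilipschitz}, we may thus assume that $\rho\phi\le1/2$ everywhere. We have $\Delta\phi=Q\phi$, where
\[
Q=\tfrac12(3V_\mu^2-1)+\tfrac12(3V_\lambda^2-1)-\tfrac12\phi^2.
\]
Let $\chi$ be a standard cutoff between $B_R$ and $B_{2R}$. Averaging \eqref{eq:hardy} for $V_\lambda$ and $V_\mu$, we obtain
\[
\frac18\int\frac{\chi^2\phi^2}{\rho^2}\le\int\bigl(|\nabla(\chi\phi)|^2+Q\chi^2\phi^2\bigr)=\int\phi^2|\nabla\chi|^2\le CR^{n-3-2\gamma_2}.
\]
Letting $R\to\infty$ gives $\phi\equiv0$, a contradiction.
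\end{proof}

The last two lemmas of this section serve only to identify the leaves with the elements of the classes $\M_a$.

\begin{lemma}\label{lem:saddle}
For every $\gamma\in(0,2)$, we have $|V_0-H(t)|\le C\rho^{-\gamma}e^{-c|t|}$.
\end{lemma}

\begin{proof}
The function $\varphi=H(t)-V_0$ vanishes on $\Cone$ and solves $(-\Delta+Q)\varphi=-Bh$, where $Q=3H^2-1+o(1)$ at infinity. We borrow from \cite[Lemma 2.4]{LS} the function $\Psi=1+3H-2H^2$. For $t\ge0$, it satisfies $1\le\Psi\le3$ and
\[
-\Psi''+(3H^2-1)\Psi=1-3H^2+6H^3\ge\tfrac12.
\]
Let $y\in\Cone$, and put $\Theta(x)=\Psi(t)(K+|x-y|^2)$. For a large fixed $K$ and all large $|y|$, we have $(-\Delta+Q)\Theta\ge1$ and $|Bh|\le C|y|^{-2}$ in $\{t>0\}\cap B_{|y|/2}(y)$. Since $\Theta>0$, the maximum principle holds in this set, and it gives $|\varphi|\le C|y|^{-2}\Theta$. Hence $|\varphi|\le C(1+t^2)\rho^{-2}$. Interpolate with the bound $|\varphi|\le Ce^{-c|t|}$ from Lemma~\ref{lem:slab}.
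\end{proof}

\begin{lemma}\label{lem:slow}
If $-1<\lambda<\mu<1$, then $\rho^\alpha(V_\mu-V_\lambda)(\rho,0)$ has a finite positive limit as $\rho\to\infty$.
\end{lemma}

\begin{proof}
As in \cite{LWW,LS}, we project onto $h$. Fix $\gamma$ with $(\alpha+1)/2<\gamma<\alpha$, and set
\[
\phi=V_\mu-V_\lambda,\qquad v=\tfrac12(V_\mu+V_\lambda),\qquad \psi=v_t.
\]
By Lemmas~\ref{lem:dichotomy}(ii) and~\ref{lem:saddle} and Schauder estimates, $\phi$ and $v-H$ are $O(\rho^{-\gamma}e^{-c|t|})$ in $\{|t|\le\rho/2\}$, together with two derivatives. We have
\[
\Delta\phi=(3v^2-1+\tfrac14\phi^2)\phi,\qquad \Delta v=v^3-v+\tfrac34v\phi^2.
\]
By \eqref{eq:commutator} and $\gamma<2$, it follows that
\[
\psi\Delta\phi-\phi\Delta\psi=-P\phi\psi+M\phi v_\rho+O(\rho^{-3\gamma}e^{-c|t|})
=-\frac N{\rho^2}\phi h+O(\rho^{-3\gamma}e^{-c|t|}).
\]
Define
\[
\xi(\rho)=\int_{-\rho/2}^{\rho/2}\phi h\,dt,\qquad
J(\rho)=\rho^{1-N}\int_{-\rho/2}^{\rho/2}(\psi\phi_\rho-\phi\psi_\rho)\,\omega\,dt.
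\]
Boundary terms at $|t|=\rho/2$ are exponentially small. Using \eqref{eq:laplacian}, we obtain
\[
\rho\xi'=J+O(\rho^{1-2\gamma}),\qquad \rho J'=-N\xi+(1-N)J+O(\rho^{2-3\gamma}).
\]
In the variable $\log\rho$, this system has constant coefficients and eigenvalues $-\alpha,-\beta$. Since $3\gamma-2>2\gamma-1>\alpha$, variation of constants gives $\xi=b\rho^{-\alpha}+O(\rho^{-\gamma'})$ for some $b\ge0$ and $\gamma'>\alpha$.

By Harnack's inequality, $\phi\le C\xi(\rho)$ on $\Gamma_{V_\lambda}$ for large $\rho$. Proposition~\ref{prop:separation} therefore gives $b>0$, and Lemma~\ref{lem:dichotomy}(i) gives $\phi\le C\rho^{-\alpha}e^{-c|t|}$.

Let $\phi_\infty$ be any limit of $\rho_j^\alpha\phi(\rho_j+\cdot,\cdot)$ with $\rho_j\to\infty$. It solves $\dv(h^2\nabla(\phi_\infty/h))=0$ in $\R^2$. For a cutoff $\chi$ at scale $R$, this gives
\[
\int h^2\chi^2|\nabla(\phi_\infty/h)|^2\le4\int\phi_\infty^2|\nabla\chi|^2\le C/R.
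\]
Hence $\phi_\infty$ is a multiple of $h$, and necessarily $\phi_\infty=bh/\sigma$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{lemma}\label{lem:rigidity}
Every centered solution is a leaf.
\end{lemma}

\begin{proof}
Let $u$ be centered, and fix $\gamma_2\in(\alpha,\beta)$. By Proposition~\ref{prop:separation}, the bound $u-V_\mu=O(|x|^{-\gamma_2})$ holds in $\R^n$ for at most one $\mu\in(-1,1)$. For every other $\mu$, Lemma~\ref{lem:dichotomy}(ii) with $\gamma_1=1/2$ shows that $u-V_\mu$ has one strict sign on $\Gamma_u\setminus B_{R_0}$, for some $R_0$. We claim that $u$ and $V_\mu$ are then ordered in all of $\R^n$.

Suppose that $u<V_\mu$ on $\Gamma_u\setminus B_{R_0}$; the other case is symmetric. Enlarge $R_0$ so that $|u-V_\mu|<1/100$ outside $B_{R_0}$. Let $\mu'\in[\mu,1)$ be the smallest number such that $u\le V_{\mu'}$ on $\overline B_{R_0}$. At any point where $u>V_{\mu'}$, we have $|u|>3/4$ and $u-V_{\mu'}<1/100$. The coefficient in \eqref{eq:difference} thus exceeds $1/2$ at such points. Lemma~\ref{lem:decay}, with $d\to\infty$, gives $u\le V_{\mu'}$ in $\R^n$.

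If $\mu'>\mu$, then $u$ touches $V_{\mu'}$ in $\overline B_{R_0}$, and so $u\equiv V_{\mu'}>V_\mu$. This is impossible, since $\Gamma_u$ is unbounded. Hence $u\le V_\mu$, which proves the claim.

The order is determined by the values at the origin. With at most one exception, $u\le V_\mu$ for $\mu>u(0)$ and $u\ge V_\mu$ for $\mu<u(0)$. By \eqref{eq:bilipschitz}, $u=V_{u(0)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foliation}]
Since $V_0=0$ on $\Cone$, Lemma~\ref{lem:slow} shows that
\[
a(\lambda)=\frac1{c_mh(0)}\lim_{\rho\to\infty}\rho^\alpha V_\lambda(\rho,0)
\]
is a well-defined, strictly increasing function on $(-1,1)$. It is odd because $V_{-\lambda}=-V_\lambda^*$.

Each leaf is centered, so $V_\lambda-H\to0$ uniformly at infinity and $\partial_tV_\lambda\to h$ uniformly for $|t|\le1$. Hence, for large $\rho$, we have $\sgn V_\lambda=\sgn(t-f(\rho))$ for a smooth function $f\to0$. By the mean value theorem, $0=V_\lambda(\rho,0)+(h(0)+o(1))f(\rho)$. Therefore $V_\lambda\in\M_{a(\lambda)}$.

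Conversely, let $u\in\M_a$. By Lemma~\ref{lem:slab}, Proposition~\ref{prop:center}, and Lemma~\ref{lem:rigidity}, we have $u=\pm V_\lambda(\cdot-x_0)$. The sign is positive, since $u>0$ for large $t$. The nodal set of $u$ approaches $\Cone$, so $u\to0$ along $\Cone$. This forces $x_0\cdot\nabla t=0$ on $\Cone$, that is, $x_0=0$. Thus $u=V_\lambda$ and $a=a(\lambda)$. In particular, $\M_a$ has at most one element.

By \cite[Theorem 1, Propositions 7 and 13]{LWW}, the set $\M_a$ is nonempty for every $a\in\R$. Hence $\lambda\mapsto a(\lambda)$ is an increasing bijection of $(-1,1)$ onto $\R$, and therefore a homeomorphism. Since $U_{a(\lambda)}=V_\lambda$, assertions (i)--(iii) follow from Proposition~\ref{prop:leaves} and interior elliptic estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification} and Corollary~\ref{cor:invariant}]
The functions $U_a$ are centered global minimizers, so (i) implies (iii) and (iv). Theorem~\ref{thm:known}(ii) shows that (iii) implies (ii), and Lemma~\ref{lem:slab} shows that (iv) implies (ii). Proposition~\ref{prop:center} and Lemma~\ref{lem:rigidity} show that (ii) implies (i). Corollary~\ref{cor:invariant} now follows from Corollary~\ref{cor:centered}.
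\end{proof}

\appendix

\section{The pointwise inequality}\label{app:pointwise}

We prove Lemma~\ref{lem:pointwise}. Recall that $z=t/\rho\in(0,1)$, $y=f_\rho/f_t\ge0$, and $\xi=zy\ge0$. Put
\[
d=1+4\xi,\qquad \sg=\frac5{2d},\qquad \sk=\frac{5(1+2\xi)}{2d^2},\qquad \tau=\nabla\rho-y\nabla t.
\]
Primes denote derivatives in $\xi$. Then $Z_f=\nabla\log f_t+Y$, where $Y=z\sg\nabla y-\rho^{-1}\sk\tau$. Let $\mathcal R$ be the left-hand side of \eqref{eq:pointwise}.

\subsection{An identity for \texorpdfstring{$\mathcal R$}{R}}
We have
\[
-\dv Z_f-|Z_f|^2=-\frac{\Delta f_t}{f_t}-\frac{\dv(f_t^2Y)}{f_t^2}-|Y|^2.
\]
By \eqref{eq:laplacian} and \eqref{eq:commutator},
\begin{gather*}
\frac{\Delta f_t}{f_t}=\frac{(\Delta f)_t}{f_t}+P-My,\qquad
\frac{\dv(f_t^2\tau)}{f_t^2}=y_t+A-yB,\\
\frac{\dv(f_t^2\nabla y)}{f_t^2}=\frac{(\Delta f)_\rho-y(\Delta f)_t}{f_t}-M(1-y^2).
\end{gather*}
Since $Xf=d\,f_t$,
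\[
\frac{(1-\xi\sg)(\Delta f)_t+z\sg(\Delta f)_\rho}{f_t}=\frac38\frac{(\Delta f)_t}{f_t}+\frac58\frac{X(\Delta f)}{Xf}.
\]
The third derivatives of $f$ therefore cancel in $\mathcal R$, and
\begin{align*}
\mathcal R={}&-P+My+z\sg M(1-y^2)+\frac\sk\rho(A-yB)\\
&-\nabla(z\sg)\cdot\nabla y+\frac\sk\rho y_t+\tau\cdot\nabla\frac\sk\rho-|Y|^2.
\end{align*}
After multiplication by $\rho^2$, the first line becomes
\[
N\,\frac{-1-z^2+2\xi+2\sg(z^2-\xi^2)+\sk(1+\xi)(1-z^2)}{(1-z^2)^2}
=N\,\frac{(1-z^2)n_0+z^2n_1}{(1-z^2)^2},
\]
where
\begin{align*}
n_0&=2\xi-1-2\xi^2\sg+(1+\xi)\sk=\frac{3(1+\xi+8\xi^3)}{2d^2},\\
n_1&=2(1-\xi)\bigl((1+\xi)\sg-1\bigr)=\frac{3(1-\xi)^2}d.
\end{align*}

For the second line, we use the orthonormal frame $(\nabla\rho,\nabla t)$. In this frame, $\rho\nabla z=(-z,1)$, $\tau=(1,-y)$, and $\nabla\xi=y\nabla z+z\nabla y$. Set $(p_1,p_2)=(ty_\rho,ty_t)$. After multiplication by $\rho^2$, the second line becomes
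\begin{equation}\label{eq:quadratic}
\Sigma(p_1^2+p_2^2)+\ell_1p_1+y\ell_2p_2-\sk-(\xi+y^2)\sk'-(1+y^2)\sk^2.
\end{equation}
The coefficients are computed from
\[
(\xi\sg)'=\frac5{2d^2},\qquad \sk'=-\frac{5(3+4\xi)}{d^3},\qquad \sk'+2\sg\sk=\frac{5(2\xi-1)}{2d^3}.
\]
They are
\begin{gather*}
\Sigma=-\sg'-\sg^2=\frac{15}{4d^2},\qquad
\ell_1=(\xi\sg)'+\sk'+2\sg\sk=\frac{15\xi}{d^3},\\
\ell_2=\frac{\sk-(\xi\sg)'}\xi-(\sk'+2\sg\sk)=\frac{15(1+2\xi)}{2d^3}.
\end{gather*}

\subsection{The lower bound}
Minimizing \eqref{eq:quadratic} over $p_1$ and $p_2$ gives the lower bound $c_1y^2-c_0$, where
\begin{align*}
c_1&=-\sk'-\sk^2-\frac{\ell_2^2}{4\Sigma}=\frac{5(1+8\xi+8\xi^2)}{d^4}>0,\\
c_0&=\sk+\xi\sk'+\sk^2+\frac{\ell_1^2}{4\Sigma}=\frac{35+140\xi+160\xi^2}{4d^4}\le\frac{35}{4d^2}.
\end{align*}
Since $n_0,n_1\ge0$ and $N\ge6$, we conclude that
\[
\rho^2\mathcal R\ge6n_0-\frac{35}{4d^2}=\frac14+\frac{\xi(7-4\xi+72\xi^2)}{d^2}\ge\frac14.
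\]
This proves Lemma~\ref{lem:pointwise}.\qed

\end{document}
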